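\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\rH}{\mathrm{H}}
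\newcommand{\ncl}[1]{\langle\!\langle #1 \rangle\!\rangle}

\begin{document}

\title{Finitely Annihilated Perfect Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we solve Chiodo's problem on the existence of a finitely generated perfect group that is the union of its proper normal subgroups of finite index. For every $n$, we construct a finitely presented perfect group, any $n$ elements of which lie in the kernel of a surjection onto some $\PSL_2(q)$. The profinite completion of this group is the closed normal closure of one element, but not of any $n$ elements taken from the group itself. The construction rests on a general fact about gauge groups with compact simple fibre: every finite subset of the identity component lies in a finitely generated perfect subgroup. As an application, we obtain hyperbolic homology $3$-spheres in which every $n$-component link splits completely in infinitely many finite simple covers.
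\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A finite perfect group always contains an element that survives in all of its nontrivial quotients. By compactness, so does a perfect profinite group. For a finitely generated perfect group $\Gamma$, such an element therefore exists in the profinite completion $\widehat{\Gamma}$, and one may ask whether it can be found in $\Gamma$. In the present paper, we show that it cannot in general, even if one element is replaced by any fixed number of elements. The obstruction is a mod $2$ characteristic class of a family of representations of $\Gamma$ in a compact Lie group.

\subsection{Normal generation and finite quotients}
We first recall the origin of the problem. The {\it weight} $\wt(\Gamma)$ of a group $\Gamma$ is the least number of elements whose normal closure is $\Gamma$. In 1976, Wiegold observed that nontrivial finite perfect groups have weight one, and asked whether the same is true of finitely generated perfect groups \cite[Problem 5.52]{KN}.

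Chiodo \cite{Ch} proposed to approach this question through finite quotients. He called a group {\it finitely annihilated} if each of its elements lies in a proper normal subgroup of finite index. Such a group cannot have weight one, and the problem is to find one that is finitely generated and perfect. Chiodo showed that a finitely generated group that is finite, solvable or free is finitely annihilated exactly when its abelianization is not cyclic. He also gave finitely presented examples with nontrivial cyclic abelianization. The perfect case was left open.

Wiegold's question has since been answered by Chen and Lodha \cite{CL}, who proved that a free product of two nontrivial left-orderable groups has weight at least two. Their theorem does not settle Chiodo's problem, because it says nothing about finite quotients. For example, it applies to the free product of two copies of Higman's group, which has no nontrivial finite quotient at all. The examples in \cite{CL} include residually finite groups, but adding a relation to a residually finite group may destroy all its finite quotients.

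It is convenient to express the problem in terms of a numerical invariant.

\begin{definition}
For a finitely generated group $\Gamma$, let $\kappa(\Gamma)$ be the least $k\ge 0$ for which there are $\gamma_1,\ldots,\gamma_k\in\Gamma$ such that $\Gamma/\ncl{\gamma_1,\ldots,\gamma_k}$ has no nontrivial finite quotient.
\end{definition}

Thus $\Gamma$ is finitely annihilated if and only if $\kappa(\Gamma)\ge 2$. Writing $\wt(\widehat{\Gamma})$ for the least number of topological normal generators of $\widehat\Gamma$, we have
\begin{equation}\label{ineq}
\wt(\widehat{\Gamma})\ \le\ \kappa(\Gamma)\ \le\ \wt(\Gamma)\ .
\end{equation}
When $\Gamma$ is perfect, the left-hand side is at most one. Our subject is the first inequality in \eqref{ineq}, about which lower bounds on the weight give no information.

\subsection{Main results}
Our first theorem solves Chiodo's problem.

\begin{theorem}\label{Thm1}
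For every $n\ge 1$, there is a finitely presented perfect group $\Gamma$ with the following property. Given $\gamma_1,\ldots,\gamma_n\in\Gamma$, for all but finitely many primes $\ell$ there are a power $q$ of $\ell$ and a surjection
$$
\varphi:\ \Gamma\twoheadrightarrow \PSL_2(q)\qquad\text{with}\qquad \varphi(\gamma_1)=\ldots=\varphi(\gamma_n)=1\ .
$$
In particular, $\Gamma$ is finitely annihilated and $\kappa(\Gamma)>n$.
\end{theorem}

It follows that $\kappa$ takes every positive integer value on finitely presented perfect groups (see Corollary~\ref{values}). The finite quotients in Theorem~\ref{Thm1} are congruence quotients of representations in $\SO(3)$, and the underlying statement holds for all Lie types.

\begin{theorem}\label{Thm2}
Let $G$ be a compact connected simple Lie group with trivial center, and let $n\ge1$. There is a perfect group $\Gamma$ with a finite balanced presentation such that any $n$ elements of $\Gamma$ lie in the kernel of a homomorphism $\Gamma\to G$ with dense image.
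\end{theorem}

To explain the proof, consider a bundle of groups $\cG\to B$ with fibre $G$ over a compact space $B$. Any group of sections of $\cG$ comes with a family of representations in $G$, parametrized by $B$. If the $n$-th power of the top Stiefel--Whitney class of the associated Lie algebra bundle is nonzero, then any $n$ null-homotopic sections take the value $1$ at a common point. Bundles with this property are easy to write down. The difficulty is to find a group of sections that is finitely generated, perfect and nontrivial in every fibre. The next theorem provides one.

\begin{theorem}\label{Thm3}
Let $G$ be as in Theorem~\ref{Thm2}, and let $\cG\to B$ be a bundle of groups with fibre $G$ over a compact Hausdorff space. Let $\cG_0(B)$ be the group generated by the exponentials of the continuous sections of its Lie algebra bundle. Then every finite subset of $\cG_0(B)$ is contained in a finitely generated perfect subgroup of $\cG_0(B)$.
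\end{theorem}

Finally, we give a topological application. We say that a link {\it splits completely} in a finite covering of degree $m$ if the preimage of each of its components has $m$ components.

\begin{theorem}\label{Thm4}
For every $n\ge1$, there are infinitely many hyperbolic integral homology $3$-spheres $Y$ with the following property. Given a link $L\subset Y$ with at most $n$ components, for all but finitely many primes $\ell$ there is a connected regular covering of $Y$, with deck group $\PSL_2(q)$ for some power $q$ of $\ell$, in which $L$ splits completely. Moreover, every Dehn surgery on $L$ has a connected regular covering with the same deck group.
\end{theorem}

\subsection{Relation to earlier work}
The use of topology in compact Lie groups to show that a quotient group is nontrivial goes back to Gerstenhaber and Rothaus \cite{GR}. It was developed for free products of cyclic groups by Boyer \cite{Bo} and Howie \cite{Ho}. Recently, Sadofschi Costa \cite{SC} used a family of representations in $\SU(2)$ to disprove the relative Andrews--Curtis conjecture. In these works, the presentation is given and one studies its space of representations. Here we prescribe the parameter space and the bundle first, and then construct a perfect group to fit them.

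The other ingredients also have classical prototypes. The characteristic class argument is a Borsuk--Ulam theorem for elementary abelian $2$-groups, in the style of Fadell and Husseini \cite{FH}. Swan \cite{Sw} used Stiefel--Whitney classes in a similar way to bound from below the number of generators of a projective module. For $G=\SO(3)$, the relevant class is $w_3$. The idea that powers of this class can yield lower bounds invisible to rational cohomology appears in the work of Daemi and Miller Eismeier on mod $2$ instanton homology and Dehn surgery numbers, whose announcement is reported in \cite[Section 1.1]{CL}. We use no gauge-theoretic analysis. The proof of Theorem~\ref{Thm3} combines fragmentation, as in the theory of diffeomorphism groups \cite{Ba}, with a local form of bending \cite{JM}. We also mention that Nikolov \cite{Ni} has conjectured that finitely generated perfect profinite groups contain dense finitely generated perfect subgroups. Theorem~\ref{Thm3} is a statement of the same kind for gauge groups, but we make no claim about that conjecture.

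\subsection{Outline of the paper}
Section~\ref{S2} fixes notation and contains two lemmas on compact Lie groups. We prove Theorem~\ref{Thm3} in Section~\ref{S3}, Theorem~\ref{Thm2} in Section~\ref{S4} and Theorem~\ref{Thm1} in Section~\ref{S5}. In Section~\ref{S6}, we look more closely at the case of $\SO(3)$ and prove Theorem~\ref{Thm4}.

\section{Preliminaries}\label{S2}

This section collects the facts about Lie groups and bundles that we need. Throughout the paper, $G$ is a compact connected simple Lie group with trivial center, $\g$ is its Lie algebra and $d=\dim G$. Our convention for commutators is $[x,y]=xyx^{-1}y^{-1}$. Cohomology is taken with coefficients in $\F_2$.

\subsection{Compact simple groups}
Recall that the exponential map of $G$ is surjective, and that the adjoint representation is faithful, irreducible and orthogonal. We will also use the classical fact that $G$ has a dense subgroup generated by two elements \cite{Au}.

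\begin{lemma}\label{seed}
There are elements $a_1,\ldots,a_m\in G$ that generate a perfect subgroup and have no common nonzero fixed vector in $\g$. For such elements, there are an open neighborhood $O$ of $1$ in $G$ and continuous maps $\sigma_1,\ldots,\sigma_m: O\to G$ such that $\sigma_i(1)=1$ for all $i$ and
\begin{equation}\label{section}
g=[\sigma_1(g),a_1]\,\cdots\,[\sigma_m(g),a_m]\qquad\text{for all } g\in O\ .
\end{equation}
\end{lemma}

\begin{proof}
A root subgroup of $G$ is isomorphic to $\SU(2)$ or $\SO(3)$. Hence $G$ contains a nontrivial finite perfect subgroup $A$, namely a binary icosahedral or an icosahedral group. Its fixed subspace $\g^A$ is proper. The intersection of the subspaces $\Ad(g)\,\g^A$ over all $g\in G$ is a proper invariant subspace, so it is zero. For dimension reasons, finitely many of these subspaces already have zero intersection. Let $a_1,\ldots,a_m$ be the elements of the corresponding conjugates of $A$. They generate a perfect group, because any group generated by perfect subgroups is perfect.

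For the second statement, consider the smooth map
$$
\mu:\ G^m\to G\ ,\qquad (u_1,\ldots,u_m)\mapsto [u_1,a_1]\cdots[u_m,a_m]\ .
$$
It sends $(1,\ldots,1)$ to $1$, and its differential at that point is
$$
(Y_1,\ldots,Y_m)\mapsto \sum_{i=1}^m\,(1-\Ad(a_i))\,Y_i\ .
$$
A vector orthogonal to the image is fixed by every $\Ad(a_i)^{-1}$, and is therefore zero. Thus $\mu$ is a submersion at $(1,\ldots,1)$. We take $(\sigma_1,\ldots,\sigma_m)$ to be a local section of $\mu$ through this point.
\end{proof}

\begin{lemma}\label{twogroup}
There is a finite elementary abelian $2$-subgroup $E\subset\Aut(G)$ with $\g^E=0$.
\end{lemma}

\begin{proof}
Fix a maximal torus $T$ with Lie algebra $\mathfrak t$, and set $T[2]=\{t\in T: t^2=1\}$. Let $\theta$ be a Chevalley involution, that is, an involutive automorphism of $G$ with $\theta(t)=t^{-1}$ for all $t\in T$. It fixes $T[2]$ pointwise. Hence $\theta$ and the conjugations by elements of $T[2]$ generate an elementary abelian $2$-group $E$.

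Since $G$ has trivial center, the simple roots form a basis of the character lattice of $T$. Every root is conjugate to a simple root under the Weyl group, so no root is divisible by $2$ in this lattice. Thus every root is nontrivial on $T[2]$, which gives $\g^{T[2]}=\mathfrak t$. As $\theta$ acts on $\mathfrak t$ by $-1$, we conclude that $\g^E=0$.
\end{proof}

\subsection{Bundles of groups}
Let $B$ be a compact Hausdorff space. By a {\it bundle of groups} with fibre $G$ we mean a locally trivial bundle $\cG\to B$ with fibre $G$ and structure group $\Aut(G)$. The Lie algebras of its fibres form a real vector bundle $\ad\,\cG$ of rank $d$. The continuous sections of $\cG$ form a group $\cG(B)$ under pointwise multiplication, called the {\it gauge group}. Each point $b\in B$ gives an evaluation homomorphism
$$
\rho_b:\ \cG(B)\to\cG_b\cong G\ .
$$

As in the Introduction, $\cG_0(B)$ denotes the subgroup generated by the sections $\exp\xi$, where $\xi$ is a continuous section of $\ad\,\cG$. This subgroup is normal, since a conjugate of an exponential is an exponential. Each of its elements is homotopic to the identity section, as one sees by replacing every factor $\exp\xi$ with $\exp t\xi$. We say that a section is {\it supported in} $V\subset B$ if it equals $1$ outside $V$.

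\section{Perfect subgroups of gauge groups}\label{S3}

The goal of this section is to prove Theorem~\ref{Thm3}. We introduce a class of commutators $[u,\alpha]$ that generates $\cG_0(B)$. We then show that each of them remains a product of commutators in a subgroup that need not contain $u$.

\subsection{Basic elements}
Fix $a_1,\ldots,a_m$ as in Lemma~\ref{seed}, and write $a_i=\exp X_i$ with $X_i\in\g$. Since $B$ is compact Hausdorff, we can choose
\begin{itemize}
\item an open cover $V_1,\ldots,V_J$ of $B$;
\item open sets $U_j\supset V_j$, with a trivialization of $\cG$ over each $U_j$;
\item continuous functions $f_j:B\to[0,1]$, with $f_j=1$ on $V_j$ and with the closed support of $f_j$ contained in $U_j$.
\end{itemize}
Using the trivialization over $U_j$ and extending by $1$, we define
\begin{equation}\label{alpha}
\alpha_{ji}:=\exp(f_jX_i)\ \in\ \cG_0(B)\ ,\qquad 1\le j\le J\ ,\quad 1\le i\le m\ .
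\end{equation}
On $V_j$, the section $\alpha_{ji}$ is the constant $a_i$.

\begin{definition}
A {\it basic element} is a commutator $[u,\alpha_{ji}]$, where $u\in\cG(B)$ is supported in $V_j$.
\end{definition}

\begin{lemma}\label{frag}
Every element of $\cG_0(B)$ is a finite product of basic elements.
\end{lemma}

\begin{proof}
The inverse of an exponential is an exponential, so it suffices to treat $\exp\xi$. Choose a partition of unity $\phi_1,\ldots,\phi_J$ such that the closed support of $\phi_j$ lies in $V_j$. At each point of $B$, the vectors $\phi_j\xi$ are multiples of one vector, so their exponentials commute. Therefore, for every integer $M\ge1$,
$$
\exp\xi=\delta_1^M\cdots\delta_J^M\ ,\qquad\text{where}\quad \delta_j:=\exp(\phi_j\xi/M)\ .
$$
In the trivialization over $U_j$, the section $\phi_j\xi$ is a compactly supported function with values in $\g$. Hence, for large $M$, each $\delta_j$ takes its values in the neighborhood $O$ of Lemma~\ref{seed}.

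Fix $j$, and define $u_i$ to be $\sigma_i\circ\delta_j$ on $V_j$ and $1$ elsewhere. Since $\sigma_i(1)=1$, this section equals $1$ outside the closed support of $\phi_j$, and so it is continuous. We claim that
$$
\delta_j=[u_1,\alpha_{j1}]\cdots[u_m,\alpha_{jm}]\ .
$$
Indeed, on $V_j$ this is the identity \eqref{section}, while outside $V_j$ both sides equal $1$.
\end{proof}

\begin{lemma}\label{bend}
Let $u\in\cG(B)$ be supported in $V_j$. Let $\Lambda\subset\cG(B)$ be a subgroup containing $\alpha_{ji}$ and $u\alpha_{ji}u^{-1}$ for all $i=1,\ldots,m$. Then $[u,\alpha_{ji}]\in[\Lambda,\Lambda]$ for all $i$.
\end{lemma}

\begin{proof}
The group generated by $a_1,\ldots,a_m$ is perfect. Hence there are words $c_1,\ldots,c_m$ in the commutator subgroup of the free group of rank $m$ such that $a_i=c_i(a_1,\ldots,a_m)$. The section
$$
r_i:=\alpha_{ji}\cdot c_i(\alpha_{j1},\ldots,\alpha_{jm})^{-1}
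$$
equals $1$ on $V_j$, whereas $u$ equals $1$ outside $V_j$. It follows that $ur_iu^{-1}=r_i$. Writing $\beta_i:=u\alpha_{ji}u^{-1}$, this reads
$$
\beta_i\cdot c_i(\beta_1,\ldots,\beta_m)^{-1}=\alpha_{ji}\cdot c_i(\alpha_{j1},\ldots,\alpha_{jm})^{-1}\ .
$$
Both values of $c_i$ lie in $[\Lambda,\Lambda]$. Thus $\beta_i$ and $\alpha_{ji}$ have the same image in the abelianization of $\Lambda$, and $[u,\alpha_{ji}]=\beta_i\alpha_{ji}^{-1}$ lies in $[\Lambda,\Lambda]$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm3}}
Let $\Sigma\subset\cG_0(B)$ be a finite set. By Lemma~\ref{frag}, we can write each element of $\Sigma$, and each of the sections $\alpha_{ji}$, as a product of basic elements. Fix such expressions. Let $\mathcal P$ be the finite set of pairs $(j,u)$ for which some basic element $[u,\alpha_{ji}]$ occurs in them. Define $\Lambda$ to be the group generated by
\begin{equation}\label{gens}
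\alpha_{ji}\quad(\text{all } j,i)\qquad\text{and}\qquad u\,\alpha_{ji}\,u^{-1}\quad((j,u)\in\mathcal P,\ \text{all } i)\ .
\end{equation}
This is a finitely generated subgroup of $\cG_0(B)$.

By Lemma~\ref{bend}, we have $[u,\alpha_{ji}]\in[\Lambda,\Lambda]$ for all $(j,u)\in\mathcal P$ and all $i$. The chosen expressions then show that $\Sigma$ and all the $\alpha_{ji}$ lie in $[\Lambda,\Lambda]$. So do the remaining generators $u\alpha_{ji}u^{-1}=[u,\alpha_{ji}]\,\alpha_{ji}$. Hence $\Lambda$ is perfect and contains $\Sigma$. \qed

\begin{corollary}\label{dense}
There is a finitely generated perfect subgroup $\Lambda\subset\cG_0(B)$ such that $\rho_b(\Lambda)$ is dense in $\cG_b$ for every $b\in B$.
\end{corollary}

\begin{proof}
Choose $Y,Z\in\g$ such that $\exp Y$ and $\exp Z$ generate a dense subgroup of $G$. Apply Theorem~\ref{Thm3} to the sections $\exp(f_jY)$ and $\exp(f_jZ)$, $1\le j\le J$, defined as in \eqref{alpha}. Every $b$ lies in some $V_j$, and the two sections with that index generate a dense subgroup of $\cG_b$.
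\end{proof}

\begin{remark}
The group $\Lambda$ cannot be assembled from finitely generated perfect subgroups with small support. Indeed, the generators of such a subgroup are commutator words in themselves, and commutator words vanish to second order at the identity. Hence the set of points where the subgroup evaluates trivially is both open and closed. This is why the proof kills all the $\alpha_{ji}$ in the abelianization at once, each with the help of the others.
\end{remark}

\section{Families of representations}\label{S4}

We now choose the bundle $\cG$ so that any $n$ elements of $\cG_0(B)$ are killed by a common evaluation map. Together with Corollary~\ref{dense}, this will give Theorem~\ref{Thm2}.

\subsection{The Euler class}
We write $w_d(\ad\,\cG)\in\rH^d(B)$ for the top Stiefel--Whitney class, that is, the mod $2$ Euler class, of $\ad\,\cG$.

\begin{proposition}\label{zero}
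Let $\cG$ be a smooth bundle of groups over a closed manifold $B$ such that $w_d(\ad\,\cG)^n\neq0$. Then, for any $\gamma_1,\ldots,\gamma_n\in\cG_0(B)$, there is a point $b\in B$ with $\gamma_1(b)=\ldots=\gamma_n(b)=1$.
\end{proposition}

\begin{proof}
Let $P=\cG\times_B\cdots\times_B\cG$ be the $n$-fold fibre product, and let $e:B\to P$ be its identity section. Then $e(B)$ is a closed submanifold of $P$ with normal bundle $(\ad\,\cG)^{\oplus n}$. By excision, the Thom class of this bundle defines a class in $\rH^{nd}(P,P\setminus e(B))$. Let $\tau$ be its image in $\rH^{nd}(P)$. Then $\tau$ restricts to zero on $P\setminus e(B)$, and by \cite[Theorem 11.3]{MS},
$$
e^*\tau=w_{nd}\big((\ad\,\cG)^{\oplus n}\big)=w_d(\ad\,\cG)^n\neq0\ .
$$
The section $\gamma=(\gamma_1,\ldots,\gamma_n):B\to P$ is homotopic to $e$, so $\gamma^*\tau\neq0$. Hence $\gamma$ does not factor through $P\setminus e(B)$.
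\end{proof}

\begin{proposition}\label{bundle}
For every $n\ge1$, there is a smooth bundle of groups $\cG$ with fibre $G$ over a closed manifold such that $w_d(\ad\,\cG)^n\neq0$.
\end{proposition}

\begin{proof}
Let $E\cong(\Z/2)^k$ be as in Lemma~\ref{twogroup}, and set $N=nd$. The group $E$ acts freely on $(\bS^N)^k$ by the antipodal maps of the factors. Put
$$
B=(\RP^N)^k\ ,\qquad \cG=(\bS^N)^k\times_E G\ .
$$
We have $\rH^*(B)=\F_2[x_1,\ldots,x_k]/(x_1^{N+1},\ldots,x_k^{N+1})$. Since $\g^E=0$, the representation $\g$ of $E$ is a sum of $d$ nontrivial real characters. Accordingly, $\ad\,\cG$ is a sum of $d$ line bundles, whose first Stiefel--Whitney classes $\lambda_1,\ldots,\lambda_d$ are nonzero linear forms in $x_1,\ldots,x_k$. Thus
$$
w_d(\ad\,\cG)^n=(\lambda_1\cdots\lambda_d)^n\ .
$$
The right-hand side is a nonzero polynomial of degree $N$, and the relations in $\rH^*(B)$ begin in degree $N+1$.
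\end{proof}

\subsection{Proof of Theorem~\ref{Thm2}}
Take $\cG$ as in Proposition~\ref{bundle} and $\Lambda\subset\cG_0(B)$ as in Corollary~\ref{dense}. Let $s_1,\ldots,s_r$ generate $\Lambda$. Since $\Lambda$ is perfect, $s_i=v_i(s_1,\ldots,s_r)$ for some words $v_i$ in the commutator subgroup of the free group of rank $r$. Define
\begin{equation}\label{pres}
\Gamma:=\langle\, y_1,\ldots,y_r\ \mid\ y_i=v_i(y_1,\ldots,y_r)\ ,\ 1\le i\le r\,\rangle\ .
\end{equation}
This presentation is balanced, the group $\Gamma$ is perfect, and $y_i\mapsto s_i$ defines a surjection $\pi:\Gamma\to\Lambda$. Given $\gamma_1,\ldots,\gamma_n\in\Gamma$, Proposition~\ref{zero} provides a point $b\in B$ at which all the sections $\pi(\gamma_i)$ equal $1$. The homomorphism $\rho_b\circ\pi:\Gamma\to\cG_b\cong G$ kills every $\gamma_i$, and its image $\rho_b(\Lambda)$ is dense. \qed

\section{Finite quotients}\label{S5}

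In this section, we pass from dense representations to finite ones. A finitely generated linear group is residually finite by Mal'cev's theorem \cite{Ma}, so every group in Theorem~\ref{Thm2} satisfies $\kappa(\Gamma)>n$. For $G=\SO(3)$, we can identify the finite quotients.

\subsection{Congruence quotients}
We use Dickson's theorem in the following form \cite[II.8.27]{Hu}. If $F$ is a finite field of characteristic $\ell$, then every subgroup of $\PSL_2(F)$ is solvable, or is isomorphic to $A_5$, $\PSL_2(q)$ or $\PGL_2(q)$ for a power $q$ of $\ell$. The group $\PGL_2(q)$ equals $\PSL_2(q)$ for even $q$ and is not perfect for odd $q$. Hence a perfect subgroup of order greater than $60$ is isomorphic to some $\PSL_2(q)$.

\begin{lemma}\label{reduce}
Let $\Delta$ be an infinite finitely generated perfect subgroup of $\PSL_2(\C)$. For all but finitely many primes $\ell$, the group $\Delta$ surjects onto $\PSL_2(q)$ for some power $q$ of $\ell$.
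\end{lemma}

\begin{proof}
The preimage $\tilde\Delta\subset\SL_2(\C)$ of $\Delta$ is finitely generated, so it lies in $\SL_2(R)$ for a finitely generated subring $R\subset\C$. Choose $g_1,\ldots,g_{61}\in\tilde\Delta$ with distinct images in $\Delta$. After enlarging $R$, we may assume that for $i\neq j$, each of the matrices $g_i+g_j$ and $g_i-g_j$ has an entry that is invertible in $R$.

By the Nullstellensatz, $R\otimes\Q$ maps onto a number field $K$. The image of $R$ lies in $\mathcal O_K[1/D]$ for some integer $D\ge1$. For each prime $\ell\nmid D$, we therefore have a unital homomorphism from $R$ to a finite field $F$ of characteristic $\ell$. It induces a homomorphism $\Delta\to\PSL_2(F)$, under which the $g_i$ have distinct images. The image of $\Delta$ is thus perfect of order greater than $60$, and Dickson's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm1}]
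Let $\Gamma$ be the group given by Theorem~\ref{Thm2} for $G=\SO(3)$. Any $\gamma_1,\ldots,\gamma_n\in\Gamma$ are killed by a homomorphism $\rho:\Gamma\to\SO(3)$ with dense, hence infinite, image. Now apply Lemma~\ref{reduce} to $\rho(\Gamma)\subset\SO(3)\cong\SU(2)/\{\pm1\}\subset\PSL_2(\C)$.
\end{proof}

\subsection{Consequences}
We can now describe the possible values of the first two terms in \eqref{ineq}.

\begin{corollary}\label{values}
For every $n\ge1$, there is a finitely presented perfect group $\Gamma$ with $\wt(\widehat\Gamma)=1$ and $\kappa(\Gamma)=n$.
\end{corollary}

\begin{proof}
Suppose that $\kappa(\Gamma)=k\ge1$, and that this value is attained by $\gamma_1,\ldots,\gamma_k$. Set $\Gamma'=\Gamma/\ncl{\gamma_1}$. The images of $\gamma_2,\ldots,\gamma_k$ show that $\kappa(\Gamma')\le k-1$. Conversely, lifting a tuple that attains $\kappa(\Gamma')$ and adjoining $\gamma_1$ shows that $k\le\kappa(\Gamma')+1$. Thus $\kappa(\Gamma')=k-1$. Starting from a group as in Theorem~\ref{Thm1} and repeating this step, we reach a finitely presented perfect group $\Gamma$ with $\kappa(\Gamma)=n$.

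Since $n\ge 1$, the group $\widehat\Gamma$ is nontrivial. Every finite quotient of $\Gamma$ is perfect, and so has a normal generator by Wiegold's observation (see \cite{Ch} for a proof). The sets of normal generators of these quotients form an inverse system of nonempty finite sets. Any point of the inverse limit is a topological normal generator of $\widehat\Gamma$.
\end{proof}

\section{Examples: the rotation group and $3$-manifolds}\label{S6}

In this last section, we estimate the size of our groups for $G=\SO(3)$ and transfer Theorem~\ref{Thm1} to $3$-manifolds.

\subsection{The rotation group}
For $G=\SO(3)$, we may take $E$ to be the group of diagonal matrices, so that $\g$ is the sum of the three nontrivial characters of $E\cong(\Z/2)^2$. Consider the bundle
$$
\cG=(\bS^{2n}\times\bS^n)\times_E\SO(3)\ \longrightarrow\ B=\RP^{2n}\times\RP^n\ .
$$
Here $w_3(\ad\,\cG)=x_1x_2(x_1+x_2)$, and therefore $w_3(\ad\,\cG)^n=x_1^{2n}x_2^n\neq0$. Thus a base of dimension $3n$ suffices. In particular, a finitely annihilated perfect group already arises from a family of representations over the $3$-manifold $\RP^2\times\bS^1$.

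A closed manifold of dimension $3n$ is covered by $J=3n+1$ open sets, each a disjoint union of arbitrarily small open sets. We can use such a cover for the $U_j$, and take $a_1,a_2$ to be generators of the icosahedral group, so that $m=2$. The proof of Corollary~\ref{dense} then applies Lemma~\ref{frag} to $4J$ exponentials, each of which contributes at most $2J$ pairs to $\mathcal P$. By \eqref{gens}, the group of Theorem~\ref{Thm1} can be given by a balanced presentation with at most
$$
16J^2+2J\ \le\ 18\,(3n+1)^2
$$
generators. At least $n+2$ generators are necessary, because killing all but one of the generators of a perfect group leaves the trivial group. We do not know whether the growth can be made linear in $n$.

\subsection{Homology spheres}
We need two results from hyperbolic geometry. First, every knot in a closed orientable $3$-manifold is homotopic to a knot whose complement is hyperbolic. This is a theorem of Myers \cite{My}, combined with Thurston's hyperbolization of Haken manifolds. Second, all but finitely many Dehn fillings of a hyperbolic knot complement are hyperbolic, and their volumes converge to the volume of the complement while remaining strictly smaller \cite{Th}.

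\begin{proof}[Proof of Theorem~\ref{Thm4}]
Let $\Gamma$ be the group \eqref{pres} for $G=\SO(3)$. Form a compact orientable $4$-manifold $W$ with one $0$-handle, $r$ $1$-handles and $r$ $2$-handles, the last attached along a framed link representing the relators. Then $\pi_1(W)\cong\Gamma$. The exponent sum matrix of \eqref{pres} is the identity, so $W$ is acyclic. By Poincar\'e--Lefschetz duality, $Y_0=\partial W$ is an integral homology sphere. Since $W$ is obtained from a collar of $Y_0$ by attaching handles of index at least two, $\pi_1(Y_0)$ surjects onto $\Gamma$.

Choose a null-homotopic knot in $Y_0$ with hyperbolic complement, and let $Y_k$ be the result of $1/k$ surgery on it. Each $Y_k$ is an integral homology sphere. For large $k$, these manifolds are hyperbolic, and they have infinitely many different volumes. The meridian and the longitude of the knot are both trivial in $\pi_1(Y_0)$. Hence the surjection from the group of the knot complement onto $\pi_1(Y_0)$ factors through $\pi_1(Y_k)$. We obtain a surjection $\psi:\pi_1(Y_k)\to\Gamma$.

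Now let $L$ be a link in $Y=Y_k$ with at most $n$ components, and represent its components by elements of $\pi_1(Y)$. By Theorem~\ref{Thm1}, for all but finitely many primes $\ell$, there is a surjection $\varphi:\Gamma\to\PSL_2(q)$, with $q$ a power of $\ell$, such that $\varphi\circ\psi$ kills these elements. In the corresponding regular covering, every lift of a component of $L$ is a closed loop, so $L$ splits completely. Finally, the composite surjection
$$
\pi_1(Y\setminus L)\longrightarrow\pi_1(Y)\xrightarrow{\ \varphi\circ\psi\ }\PSL_2(q)
$$
kills the meridian and the longitudes of every component of $L$. It is therefore trivial on all peripheral subgroups, and factors through the fundamental group of any Dehn surgery on $L$.
\end{proof}

\end{document}
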